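\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\a{\alpha}
\def\la{\lambda}
\def\e{\varepsilon}
\def\D{\Delta}
\def\G{\Gamma}
\def\E{\mathsf{E}^{\times}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cV{\mathcal V}
\def\p{\mathfrak p}
\def\N{\mathrm N}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{note}[theorem]{Remark}

\begin{document}

\begin{center}
\textbf{ON PRODUCT SETS OF SETS WITH BOUNDED DOUBLING}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
Annotation.
\end{center}

{\it \small
We prove a conjecture of Elekes and Ruzsa: if $|A+A|\ll |A|$, then
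$|AA|\ge |A|^2(\log |A|)^{1-2\log 2-o(1)}$. The result holds for all finite $A\subset\R$.
We also show that the exponent in the Erd\H{o}s multiplication table problem is extremal among real generalized arithmetic progressions of any fixed rank.
Both powers of the logarithm are best possible.
}

\section{Introduction}

The \textit{sum set} and the \textit{product set} of a finite set $A\subset\R$ are
$$A+A=\{a+b ~:~ a,b\in A\}\,,\qquad AA=\{ab ~:~ a,b\in A\}\,.$$
Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that one of them has size $|A|^{2-o(1)}$.
Over the reals this was recently disproved \cite{BSSZ}. It is true, however, when $|A+A|\ll|A|$, and in that case the problem is to find the correct power of the logarithm.
The best general estimate is due to Elekes and Ruzsa \cite{ER}. The following form of it comes from Solymosi's inequality \cite{soly}.

\begin{theorem}\label{t:old}
Let $A\subset\R$ be a finite set with $|A|\ge2$ and $|A+A|\le K|A|$. Then
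$$|AA|\gg \frac{|A|^2}{K^2\log|A|}\,.$$
\end{theorem}

Some power of the logarithm has to remain. For $A=\{1,\dots,N\}$, Erd\H{o}s \cite{E} showed that
\begin{equation}\label{f:table}
|AA|=N^2(\log N)^{-\delta+o(1)}\,,\qquad \delta=1-\frac{1+\log\log2}{\log2}=0.086\dots\,,
\end{equation}
and Ford \cite{F1} found the exact order. Dense subsets can have far fewer products. If we keep only the integers with $(1+o(1))\log\log N$ prime factors, then $|A|\sim N$ and $|A+A|\le(2+o(1))|A|$, while
\begin{equation}\label{f:example}
|AA|\le N^2(\log N)^{1-2\log2+o(1)}\,,\qquad 2\log2-1=0.386\dots
\end{equation}
(see \cite{XZ}). Elekes and Ruzsa \cite{ER} conjectured that no set of integers with $|A+A|\ll|A|$ has fewer products than this, up to the term $o(1)$.
Pomerance and S\'ark\"ozy \cite{PS} had proved such a bound for dense subsets of $\{1,\dots,N\}$. The strongest known results are those of Xu and Zhou \cite{XZ}, who treated progressions of rank one.

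\begin{theorem}\label{t:XZ}
Let $P\subset\Z$ be a finite arithmetic progression. Then $|PP|\ge|P|^2(\log|P|)^{-\delta-o(1)}$.
If $A\subset P$ and $|A|\gg|P|$, then $|AA|\ge|A|^2(\log|A|)^{1-2\log2-o(1)}$.
\end{theorem}

They deduced the conjecture for integer sets with $|A-A|\le(4-\e)|A|$. For an arbitrary doubling constant we know of no improvement of the exponent in Theorem \ref{t:old}, even in $\Z$.

Our first result proves the conjecture in full and extends it to the reals. Here $\E(A)$ is the number of solutions of $ab=cd$ in $A$.

\begin{theorem}\label{t:main}
Let $K\ge1$ and $\e>0$. Every sufficiently large finite set $A\subset\R$ with $|A+A|\le K|A|$ has a subset $A'$ such that
$$|A'|\ge(1-\e)|A|\,,\qquad \E(A')\le|A|^2(\log|A|)^{2\log2-1+\e}\,.$$
In particular, for fixed $K$,
$$|AA|\ge|A|^2(\log|A|)^{1-2\log2-o(1)}\,.$$
\end{theorem}

The same argument solves the multiplication table problem, up to $o(1)$ in the exponent, for the class of progressions of a given rank.

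\begin{theorem}\label{t:GAP}
Let $A=\{g_0+x_1g_1+\dots+x_sg_s ~:~ 0\le x_i<N_i\}\subset\R$ be a generalized arithmetic progression of fixed rank $s$ with $|A|=N_1\cdots N_s$. Then
$$|AA|\ge|A|^2(\log|A|)^{-\delta-o(1)}\,.$$
\end{theorem}

By (\ref{f:example}) and (\ref{f:table}), both exponents are sharp.

The main step is a description of the critical case of Solymosi's inequality for progressions (Proposition \ref{p:critical}). Either that inequality can be improved by a factor $\log|A|$ at all intermediate scales, or the progression is essentially a box in the ring of integers of a number field of very small discriminant.
To prove this we use the idea of Konyagin and Shkredov \cite{KS}: in Solymosi's argument one takes groups of $M$ consecutive slopes instead of pairs, and near equality then forces additive relations among the points on the lines of one group.
In our setting these points form lattices, as in Konyagin's work on boxes in finite fields \cite{K}. The relations become projections with small denominators, and the cross-ratios of the slopes generate the field.

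Once the field is found, we select elements according to their number of prime ideal factors. This idea is taken from \cite{E,PS,F2,XZ}. We implement it with a version of the Kubilius model \cite{Ku}.

\section{Definitions and preliminary results}

Put $r_A(\la)=|\{a\in A ~:~ a\ne0,\ \la a\in A\}|$. For sets not containing zero we have the standard relations
\begin{equation}\label{f:energy}
\begin{gathered}
\E(A)=\sum_\la r_A(\la)^2\,,\qquad |AA|\,\E(A)\ge|A|^4\,,\\
\E(A_1\cup A_2)^{1/4}\le\E(A_1)^{1/4}+\E(A_2)^{1/4}\,.
\end{gathered}
\end{equation}
Two sets are \textit{$m$-equivalent} if each is covered by at most $m$ translates of the other. If $A$ is covered by $m$ translates of $A'$, then the pigeonhole principle gives
\begin{equation}\label{f:cover}
r_{A'-A'}(\la)\ge r_A(\la)/m^2-1\,.
\end{equation}
Ruzsa's covering lemma says that $A$ is covered by $|A+A'|/|A'|$ translates of $A'-A'$.

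Let $\G$ be a lattice of full rank in a real space of dimension $d$, let $B$ be a compact convex body symmetric about the origin, and let $\varphi$ be a linear functional.
We call $P=\varphi(\G\cap B)$ a \textit{convex progression} of \textit{rank} $d$ and \textit{volume} $n=|\G\cap B|$, and we put $P[h]=\varphi(\G\cap hB)$.
All implied constants may depend on $d$.
In any subspace spanned by lattice vectors, $\vol$ is normalized so that the lattice has covolume one.
The next lemma is standard, see \cite[Chapter 3]{TV}.

\begin{lemma}\label{l:lattice}
{\rm(a)} For $h\ge1$, the set $\G\cap hB$ is covered by $O(h^d)$ translates of $\G\cap B$.

{\rm(b)} One has $|\G\cap B|\gg\vol B$. If $\G\cap B$ spans the space, then also $|\G\cap B|\ll\vol B$.
\end{lemma}

The set $\{g_0+x_1g_1+\dots+x_sg_s ~:~ 0\le x_i<N_i\}$ lies in the convex progression
\begin{equation}\label{f:hull}
\{x_0g_0+x_1g_1+\dots+x_sg_s ~:~ x_i\in\Z,\ |x_0|\le1,\ |x_i|\le N_i\ (i\ge1)\}
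\end{equation}
of rank $s+1$ and volume $O(N_1\cdots N_s)$. Hence Freiman's theorem for torsion-free groups \cite[Chapter 5]{TV} takes the following form: if $|A+A|\le K|A|$, then $A$ lies in a convex progression of rank $O_K(1)$ and volume $O_K(|A|)$.

We now state Solymosi's sector argument for groups of slopes. Write $\G^2=\G\times\G$, $B^2=B\times B$ and $\Phi(u,v)=(\varphi(u),\varphi(v))$. Let $l_\la\subset\R^2$ be the line $y=\la x$, and put
$$\cA^*_\la=B^2\cap\Phi^{-1}(l_\la)\,,\qquad \cA_\la=\G^2\cap\cA^*_\la\,.$$
For a finite set $U$ of slopes, $C_U$ and $C^*_U$ denote the convex hulls of $\bigcup_{\la\in U}\cA_\la$ and $\bigcup_{\la\in U}\cA^*_\la$.

\begin{lemma}\label{l:sectors}
Let $M\ge2$ and let $S$ be a set of slopes with $r_P(\la)\ge1$. Form $\lfloor|S|/M\rfloor$ disjoint groups $U$, each consisting of $M$ consecutive elements of $S$. Then
$$\sum_U\big(|\G^2\cap C_U|+\vol C^*_U\big)\ll n^2\,.$$
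\end{lemma}
{\bf Proof of the lemma.}
Let $\la'<\la''$ be the extreme elements of $U$, and write
$$\Phi(z)=f_1(z)(1,\la')+f_2(z)(1,\la'')\,.$$
On $\bigcup_{\la\in U}\cA_\la$ the functionals $f_1,f_2$ never have opposite signs. This set is symmetric, and $f_i$ attains a positive maximum on it at some point $z_i$.
Therefore $f_1$ and $f_2$ are positive on $2z_1+2z_2+C_U$. So a lattice translate of $C_U$ lies in $5B^2$ and is mapped by $\Phi$ into the open sector spanned by $(1,\la')$ and $(1,\la'')$.
These sectors are disjoint for different groups. Hence $\sum_U|\G^2\cap C_U|\le|\G^2\cap5B^2|\ll n^2$.
The same argument with $\cA^*_\la$ gives $\sum_U\vol C^*_U\le\vol(5B^2)\ll n^2$.

\bigskip

As a special case we recover the bound of \cite{soly}.

\begin{cor}\label{c:sol}
For $\tau\ge1$ there are $O(n^2/\tau^2)$ slopes with $r_P(\la)\ge\tau$. Thus every dyadic range of values of $r_P$ contributes $O(n^2)$ to $\sum_\la r_P(\la)^2$.
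\end{cor}
{\bf Proof of the corollary.}
We may assume that $\tau\le n$. Take $M=2$. If $U=\{\la,\mu\}$, then $\cA_\la+\cA_\mu\subset2C_U$ has at least $\tau^2$ elements. So $|\G^2\cap C_U|\gg\tau^2$ by Lemma \ref{l:lattice}(a), and Lemma \ref{l:sectors} applies.

\bigskip

Let $F\subset\R$ be a number field of degree $k\le d$, with ring of integers $\cO$ and discriminant $\pm D$, $D>0$. The letter $\sigma$ runs over the $k$ embeddings of $F$ in $\mathbb C$. The box
$$\cO(X)=\{x\in\cO ~:~ |\sigma x|\le X\ \mbox{for all }\sigma\}$$
is a convex progression of rank $k$, and $|\cO(X)|\gg X^k/\sqrt D$ by Lemma \ref{l:lattice}(b). For $\la\in F^\times$ define the denominator ideal and the height by
$$\mathfrak d(\la)=\{x\in\cO ~:~ \la x\in\cO\}\,,\qquad H(\la)=\N\mathfrak d(\la)\prod_\sigma\max(1,|\sigma\la|)\,.$$

\begin{lemma}\label{l:heights}
{\rm(a)} Let $\mathfrak a$ be a nonzero ideal, let $c_\sigma=c_{\bar\sigma}>0$, and put $W=\prod_\sigma c_\sigma/\N\mathfrak a$. The number of nonzero $x\in\mathfrak a$ with all $|\sigma x|\le c_\sigma$ is $O(W)$. It is positive if $W\ge\sqrt D$.

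{\rm(b)} For $\la,\mu\in F^\times$, the number of $x\ne0$ with $x,\la x,\mu x,\la\mu x\in\cO(X)$ is $O(X^k/(H(\la)H(\mu)))$.

{\rm(c)} If $Z^k\ge\sqrt D\,H(\la)$, then $\la=u/v$ with $u,v\in\cO(Z)$. In particular, $O(Dh^2)$ elements of $F^\times$ have height at most $h$.
\end{lemma}
{\bf Proof of the lemma.}
A nonzero element of $\mathfrak a$ has norm at least $\N\mathfrak a$ in absolute value. So there are no solutions in (a) if $W<1$.
If $W\ge1$, cut the region into $O(W)$ pieces of diameter less than $c_\sigma W^{-1/k}$ in each coordinate $\sigma$. Each piece contains at most one element of $\mathfrak a$. The second assertion of (a) is Minkowski's theorem.

For (b), apply (a) with $\mathfrak a=\mathfrak d(\la)\mathfrak d(\mu)$ and $c_\sigma=X/(\max(1,|\sigma\la|)\max(1,|\sigma\mu|))$.
For (c), apply it with $\mathfrak a=\mathfrak d(\la)$ and $c_\sigma=Z/\max(1,|\sigma\la|)$ to find $v$.

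\bigskip

Finally, we need Mertens' formula with some uniformity in the field.

\begin{lemma}\label{l:mertens}
For $0<\eta<1$ and $T\ge e^{1/\eta}$,
$$\sum_{\N\p\le T}\frac1{\N\p}=\log\log T+O(\eta\log D)+O_\eta(1)\,.$$
\end{lemma}
{\bf Proof of the lemma.}
Put $s=1+1/\log T$. At most $k$ prime ideals lie over each rational prime, so the sum equals $\log\zeta_F(s)+O(1)$.
The completed zeta function of $F$, multiplied by $s(s-1)$, is entire, and its Hadamard product shows that it increases on $[1,\infty)$. On $[1,2]$ it has order $D^{s/2}(s-1)\zeta_F(s)$.
Comparing its values at $1$, $s$ and $1+\eta$, we get
$$\rho\,D^{-\eta/2}\ll(s-1)\zeta_F(s)\ll_\eta D^{\eta/2}\,,$$
where $\rho$ is the residue of $\zeta_F$ at $1$. The Brauer--Siegel theorem for fields of bounded degree \cite{Br} states that $\rho\gg_\eta D^{-\eta}$, and the lemma follows.

\section{The proof of the main results}

The following lemma contains the geometric part of the argument.

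\begin{lemma}\label{l:main}
Let $P$ be a convex progression of rank $d$ and volume $n$. Let $R$ be sufficiently large in terms of $d$, and put $t=R^{2d+3}$. Suppose that

{\rm(i)} $\varphi$ is injective on $\G\cap tB$;

{\rm(ii)} $\G\cap t^{-1}B$ spans the space;

{\rm(iii)} for some $\tau\ge t$, the set $S=\{\la ~:~ r_P(\la)\ge\tau\}$ has at least $\max(t,n^2/(R\tau^2))$ elements.

\noindent Then there are a number field $F\subset\R$ of degree $d$, a basis $b_1,\dots,b_d\in\cO(R^{O(1)})$ of $F$ over $\Q$, and numbers $\xi\ne0$, $X\ge1$ such that $P$ is $R^{O(1)}$-equivalent to $\xi\cO(X)$ and $R^{-O(1)}X^d\le n\ll X^d$.
\end{lemma}
{\bf Proof of the lemma.}
Let $\cV$ be the $2d$-dimensional space containing $\Lambda=\G^2$. Let $W_\la$ be the linear span of $\cA_\la$, and put $\Lambda_\la=\Lambda\cap W_\la$.

\medskip
\textit{Step 1. Removing slopes with $\dim W_\la<d$.}
For such a slope in $S$, Lemma \ref{l:lattice}(a) inside $W_\la$ shows that $\gg\tau R^{1-d}$ points of $\cA_\la$ lie in $R^{-1}B^2$. By (i), $r_{P[1/R]}(\la)\gg\tau R^{1-d}$.
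By (ii) and Lemma \ref{l:lattice}(b), the volume of $P[1/R]$ is $O(nR^{-d})$.
Corollary \ref{c:sol} now shows that there are $O(n^2/(R\tau)^2)$ such slopes. We delete them, and at least half of $S$ remains.

\medskip
\textit{Step 2. Choosing a group.}
Put $M=\lceil R^{2d+1}\rceil$. By Lemma \ref{l:sectors} there is a group $U$ of $M$ remaining slopes with
\begin{equation}\label{f:group}
|\Lambda\cap C_U|+\vol C^*_U\ll MR\tau^2\,.
\end{equation}
Let $\la\ne\mu$ lie in $U$. By Lemma \ref{l:lattice}(b), the $t$-fold dilate of the convex hull of $\cA_\la$ contains $\gg t^{\dim W_\la}\tau$ lattice points, and similarly for $\mu$.
Add the points of these two dilates. By (i) the sums are distinct, and they lie in $2tC_U\cap(W_\la+W_\mu)$. Thus Lemma \ref{l:lattice}(a) gives
$$t^{\dim W_\la+\dim W_\mu}\,\tau^2\ll t^{\dim(W_\la+W_\mu)}MR\tau^2\,.$$
Since $t\gg R\cdot MR$, the sum $W_\la+W_\mu$ is direct. In view of Step 1,
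$$\dim W_\la=d\,,\qquad \cV=W_\la\oplus W_\mu\,.$$

By John's theorem we can choose a Euclidean norm on $\cV$ whose unit ball is comparable with $C^*_U$. Write $\D(\cdot)$ for the Euclidean covolume of a lattice in its span. From (\ref{f:group}) and Lemma \ref{l:lattice}(b),
\begin{equation}\label{f:covol}
\D(\Lambda)\gg\frac1{MR\tau^2}\,,\qquad \D(\Lambda_\la)\ll\frac1\tau\,.
\end{equation}
Let $\theta_{\la\mu}\le1$ be the volume of the parallelepiped spanned by orthonormal bases of $W_\la$ and $W_\mu$. Then
\begin{equation}\label{f:index}
1\le[\Lambda:\Lambda_\la+\Lambda_\mu]=\theta_{\la\mu}\frac{\D(\Lambda_\la)\D(\Lambda_\mu)}{\D(\Lambda)}\ll\theta_{\la\mu}MR\,.
\end{equation}
Let $\pi_{\la\mu}$ be the projection onto $W_\la$ along $W_\mu$. By (\ref{f:index}) and Cramer's rule, its norm is $O(MR)$. Its product with the index in (\ref{f:index}), a positive integer of size $O(MR)$, maps $\Lambda$ into itself.
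Moreover $\Phi\pi_{\la\mu}=\bar\pi_{\la\mu}\Phi$, where $\bar\pi_{\la\mu}$ is the projection of $\R^2$ onto $l_\la$ along $l_\mu$.

\medskip
\textit{Step 3. No nonzero proper subspace spanned by lattice vectors is invariant under all the $\pi_{\la\mu}$.}
Suppose that $\cV'$ is such a subspace, and give $\cV''=\cV/\cV'$ the quotient norm. A prime will denote intersection with $\cV'$, and a double prime the image in $\cV''$. Invariance gives
$$\cV'=W'_\la\oplus W'_\mu\,,\qquad \cV''=W''_\la\oplus W''_\mu\qquad(\la\ne\mu)\,.$$
As $M\ge3$, each summand has half the dimension of its ambient space. Orthogonal projection does not increase volume, so
$$\D(\Lambda)=\D(\Lambda')\D(\Lambda'')\,,\qquad \D(\Lambda'_\la)\D(\Lambda''_\la)\le\D(\Lambda_\la)\ll1/\tau\,.$$
Let $\D_0$ be a median of the numbers $\D(\Lambda'_\la)$. There are sets $U',U''\subset U$, each of size at least $M/2$, such that $\D(\Lambda'_\la)\le\D_0$ on $U'$ and $\D(\Lambda''_\la)\ll1/(\tau\D_0)$ on $U''$.
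Define $\theta'_{\la\mu}$ and $\theta''_{\la\mu}$ in the same way as $\theta_{\la\mu}$, and let $\theta'$ and $\theta''$ be their minima over distinct pairs in $U'$ and $U''$ respectively. Since the index of a sublattice is at least one,
\begin{equation}\label{f:twoparts}
\D(\Lambda)=\D(\Lambda')\D(\Lambda'')\ll\theta'\D_0^2\cdot\theta''(\tau\D_0)^{-2}=\theta'\theta''/\tau^2\,.
\end{equation}

Choose unit vectors $n_\la\in\cV'$ orthogonal to $W'_\la$. The basis vectors of $W'_\la$ and $W'_\mu$ all have inner product at most $|n_\la-n_\mu|$ with $n_\la$ in absolute value. Hence $\theta'_{\la\mu}\ll|n_\la-n_\mu|$.
The pigeonhole principle on the sphere gives $\theta'\ll M^{-1/(2d)}$. In the same way $\theta''\ll M^{-1/(2d)}$.

One of these two bounds can be improved to $O(1/M)$. The functionals $\psi_\la(u,v)=\varphi(v)-\la\varphi(u)$ vanish on $W_\la$ and lie in a two-dimensional space.
If $\Phi(\cV')\ne0$, then all but at most one of them are nonzero on $\cV'$. The corresponding vectors $n_\la$ can then be taken on a single circle, so $\theta'\ll1/M$.
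If $\Phi(\cV')=0$, then they descend to nonzero functionals on $\cV''$, and likewise $\theta''\ll1/M$.

Now (\ref{f:covol}) and (\ref{f:twoparts}) yield $M^{1+1/(2d)}\ll MR$. This contradicts the choice of $M$.

\medskip
\textit{Step 4. The field.}
The span of $\Lambda\cap\ker\Phi$ is an invariant proper subspace, so it is zero. Thus $\varphi$ identifies $\G\otimes\Q$ with a $d$-dimensional $\Q$-subspace $V\subset\R$, and $\pi_{\la\mu}$ acts on $V^2$ as $\bar\pi_{\la\mu}$.
The rational points of $W_\la$ form a $d$-dimensional space of pairs $(x,\la x)\in V^2$, so $\la V\subset V$. Hence $U$ is contained in the number field $F_0=\{\kappa\in\R ~:~ \kappa V\subset V\}$.

Fix distinct $\la_1,\la_2,\la_3\in U$, and write $(1,\la_3)=e_1+e_2$ with $e_i\in l_{\la_i}\cap F_0^2$. For $\la\in U\setminus\{\la_2\}$, the line $l_\la$ is spanned by $e_1+\kappa_\la e_2$ for some $\kappa_\la\in F_0$, a cross-ratio of the four slopes. Let $F$ be the field generated by all $\kappa_\la$.
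In the basis $e_1,e_2$, every $\bar\pi_{\la\mu}$ has entries in $F$. So for $0\ne x\in V$ the subspace $x(Fe_1+Fe_2)\subset V^2$ is invariant. By Step 3 it equals $V^2$, and therefore $[F:\Q]=d$.

Put $I_1=\pi_{\la\la_2}-\pi_{\la_1\la_2}$ and $I_2=\pi_{\la_3\la_1}-\pi_{\la_2\la_1}$. The corresponding map of $\R^2$ for $I_1$ sends $e_1\mapsto\kappa_\la e_2$, $e_2\mapsto0$, and the one for $I_2$ sends $e_1\mapsto0$, $e_2\mapsto e_1$.
Consequently $I_1I_2+I_2I_1$ acts on $V^2$ as multiplication by $\kappa_\la$.

For $\gamma\in F$, let $\tilde\gamma$ be the real linear map of $\G\otimes\R$ that extends multiplication by $\gamma$ on $V$. By Step 2, some positive integer multiple $\gamma_\la$ of $\kappa_\la$ satisfies
$$\tilde\gamma_\la\G\subset\G\,,\qquad (\tilde\gamma_\la\oplus\tilde\gamma_\la)\,C^*_U\subset R^{O(1)}C^*_U\subset R^{O(1)}B^2\,.$$
For $u\in B$, the vector $(u,\la u)/\max(1,|\la|)$ lies in $\cA^*_\la\subset C^*_U$. Here $\la u$ is the ordinary real multiple of $u$. It follows that $\tilde\gamma_\la B\subset R^{O(1)}B$.

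The monomials of degree less than $d$ in the $\gamma_\la$ span $F$. Choose a basis $b_1,\dots,b_d$ among them. Then $\tilde b_i\G\subset\G$ and $\tilde b_iB\subset R^{O(1)}B$. So $b_i$ is an algebraic integer. Its conjugates are eigenvalues of $\tilde b_i$, whence $b_i\in\cO(R^{O(1)})$.

\medskip
\textit{Step 5. The box.}
Let $u_0$ be a shortest nonzero vector of $\G$ in the norm with unit ball $B$, and let $1/X$ be its length. Then $X\ge1$, and $n\ll X^d$ by Lemma \ref{l:lattice}(a).
Put $\xi=\varphi(u_0)$, and divide $\varphi$ by $\xi$. The set
\begin{equation}\label{f:B}
\cB(X)=\{x_1b_1+\dots+x_db_d ~:~ x_i\in\Z,\ |x_i|\le X\}
\end{equation}
has $\gg X^d$ elements. It lies in $P[R^{O(1)}]$, because $b_i=\varphi(\tilde b_iu_0)$, and it also lies in $\cO(R^{O(1)}X)$.
In particular $X^d\le R^{O(1)}n$. Both $P$ and $\cO(X)$ have volume $O(X^d)$. By Ruzsa's covering lemma and Lemma \ref{l:lattice}(a), both are $R^{O(1)}$-equivalent to $\cB(X)-\cB(X)$. The lemma is proved.

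\bigskip

From now on $P$ is a convex progression of fixed rank $d$ and large volume $n$, with $|P|\ge n/\log n$. We put
$$L=\log n\,,\qquad \ell=\log\log n\,.$$
We write $a\lesssim b$ if $a\le L^{O(1)}b$, and $a\approx b$ if $a\lesssim b\lesssim a$. Let $C_1=C_1(d)$ be a large constant. We call $P$ \textit{critical} if, for some $\tau$ with $L^{C_1}\le\tau\le nL^{-C_1}$, at least $n^2/(L\tau^2)$ slopes satisfy $r_P(\la)\ge\tau$.

\begin{proposition}\label{p:critical}
Let $P$ be critical. Then there are a number field $F\subset\R$ of degree $k\le d$, a basis $b_1,\dots,b_k\in\cO(L^{O(1)})$ of $F$, and numbers $\xi\ne0$, $X\ge1$ such that $X^k\approx n$ and $P$ is $L^{O(1)}$-equivalent to $\xi\cO(X)$.
In particular, $D\lesssim1$ and the index of $\sum_i\Z b_i$ in $\cO$ is $\lesssim1$.
\end{proposition}
{\bf Proof of the proposition.}
We first find a progression $P'=\varphi'(\G'\cap B')$ of rank at most $d$ which is $m$-equivalent to $P$, where $L\le m\lesssim1$, and which has the following properties for $t=m^{8(2d+3)}$:
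$$\G'\cap t^{-1}B'\ \mbox{spans the space}\,,\qquad \varphi'\ \mbox{is injective on }\G'\cap2tB'\,.$$
This is the usual rank reduction. Start with $P'=P$ and $m=L$.

If the first property fails, intersect $\G'$ and $B'$ with the span of $\G'\cap t^{-1}B'$. The new progression contains $P'[1/t]$ and is contained in $P'$.

If the second property fails, take a nonzero $z\in\G'\cap4tB'$ with $\varphi'(z)=0$, and project $\G'$ and $B'$ along $z$. A lattice point of the new body lifts to a lattice point of $(1+2t)B'$. So the new progression contains $P'$ and is contained in $P'[1+2t]$.

In both cases the rank drops. By Lemma \ref{l:lattice}(a), the new progression is $t^{d+1}$-equivalent to $P$, and we replace $m$ by $t^{d+1}$. The process stops after at most $d$ steps. The final rank is positive because $|P|>m$.

The progression $P'[2]$ has volume $O(mn)$. By (\ref{f:cover}), every slope with $r_P(\la)\ge\tau$ has $r_{P'[2]}(\la)\ge\tau/(2m^2)$. If $C_1$ is large enough, then Lemma \ref{l:main} applies to $P'[2]$ with $R=m^8$, and it gives $F$, $b_i$, $\xi$ and $X$.
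The last assertion holds because $D\,[\cO:\sum_i\Z b_i]^2=|\det(\sigma b_i)|^2$.

\bigskip

In the critical case we divide $P$ by $\xi$, which changes no energies, and so assume that $\xi=1$. For a large constant $C_2=C_2(d)$ put
$$\cN=\{a\in F ~:~ ma\in\cO(L^{C_2}X)\ \mbox{for some positive integer }m\le L^{C_2}\}\,.$$
If $P$ is not critical, put $\cN=\{0\}$. The part of $P$ outside $\cN$ has very small energy.

\begin{lemma}\label{l:outside}
One has $\E(P\setminus\cN)\ll n^2\ell$.
\end{lemma}
{\bf Proof of the lemma.}
Let $C\ge C_1$ be a large constant. By Corollary \ref{c:sol}, the slopes with $r_P(\la)\le L^C$ or $r_P(\la)\ge nL^{-C}$ contribute $O(n^2\ell)$.
For $L^C\le\tau\le nL^{-C}$, let $S$ be the set of ratios $\la$ of two elements of $P\setminus\cN$ with $r_P(\la)\ge\tau$.
It suffices to prove that $|S|<n^2/(L\tau^2)$, since then each of the $O(L)$ remaining dyadic ranges contributes $O(n^2/L)$.
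This bound holds by definition if $P$ is not critical. So let $P$ be critical, and suppose that the bound fails. The exponents hidden in $\lesssim$ below do not depend on $C$ or $C_2$.

Cover $P$ by $\lesssim1$ translates of $\cO(X)$. By (\ref{f:cover}), every $\la\in S$ has $r_{\cO(2X)}(\la)\gtrsim\tau$. Hence $\la\in F^\times$, and $H(\la)\lesssim n/\tau$ by Lemma \ref{l:heights}(b).
By Lemma \ref{l:heights}(c) we can write $\la=u/v$ with $u,v\in\cO(Z)$, where $Z$ does not depend on $\la$ and $n/\tau\le Z^k\lesssim n/\tau$.

For each $\la\in S$ choose $a\in P\setminus\cN$ with $\la a\in P$. Let $y+\cO(X)$ and $y'+\cO(X)$ be translates from our cover which contain $a$ and $\la a$. Then
$$uy-vy'\in\cO(2XZ)\,.$$
Since $|S|\gtrsim Z^{2k}$, some triple $(y,y',v)$ occurs with $\gtrsim Z^k$ different values of $u$.
Take differences of these values, and recall that $Z^k\ge L^C$. We obtain $\gtrsim Z^k$ nonzero elements $x\in\cO(2Z)$ with $xy\in\cO(4XZ)$. In particular $y\in F$.

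If $y\ne0$, then all these $x$ lie in $\mathfrak d(y)$ and satisfy $|\sigma x|\le2Z/\max(1,|\sigma y|/(2X))$. Lemma \ref{l:heights}(a) gives $\N\mathfrak d(y)\lesssim1$ and $|\sigma y|\lesssim X$ for all $\sigma$.
So $y+\cO(X)\subset\cN$ if $C_2$ is large, and this inclusion is also true for $y=0$. It contradicts the choice of $a$, and the lemma follows.

\bigskip

It remains to study $P\cap\cN$ for critical $P$. Fix an integer $J\ge10$ and put $\e=1/J$. From now on the terms $o(1)$ and the implied constants may depend on $J$, with the exception of the constants in $O(\e)$. Put
$$T_j=\exp(L^{j\e})\,,\qquad \cP_j=\{\p ~:~ T_j<\N\p\le T_{j+1}\}\,,\qquad \cP=\bigcup_{j=1}^{J-2}\cP_j\,.$$
Thus $T_J=n$, and $T_1$ exceeds every fixed power of $L$. Since $\log D\ll\ell$, Lemma \ref{l:mertens} gives
\begin{equation}\label{f:primes}
\sum_{\p\in\cP_j}\frac1{\N\p}=\e\ell+o(\ell)\qquad(1\le j\le J-2)\,.
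\end{equation}
Define a symmetric set of shifts $G$, which contains $0$, and four nested sets:
$$G=P[1/(10d)]\cap\cO(X)\,,\qquad P_0=P\cap\cN\,,\qquad P_{i+1}=P_i+G\quad(i=0,1,2)\,.$$
Then $P_3\subset P[2]$. Every $a\in P_3$ satisfies $ma\in\cO(L^{O(1)}X)$ for some positive integer $m\lesssim1$. In particular, $a$ is integral at all primes of $\cP$.
Summing over the possible denominators in Lemma \ref{l:heights}, we get, for $\la,\mu\in F^\times$, $\p\in\cP$ and $i\ge1$,
\begin{equation}\label{f:quad}
|\{a\ne0 ~:~ a,\la a,\mu a,\la\mu a\in P_3\}|\lesssim\frac n{H(\la)H(\mu)}\,,
\end{equation}
\begin{equation}\label{f:div}
|\{a\in P_3\setminus\{0\} ~:~ \p^i\mid a\}|\lesssim\frac n{\N\p^i}\,.
\end{equation}
We also have
\begin{equation}\label{f:lowheight}
\sum_{\mu\in F^\times,\ H(\mu)\le T}r_{P_3}(\mu)^2\ll n^2\log T\qquad(T\ge T_1)\,.
\end{equation}
Indeed, the sum has $\lesssim T^2$ terms, so those with $r_{P[2]}(\mu)\le n/T^2$ contribute $O(n^2)$. The others lie in $O(\log T)$ dyadic ranges, to which Corollary \ref{c:sol} applies.

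The next lemma provides shifts along a line $l_\la$ which make divisibility by different primes almost independent.

\begin{lemma}\label{l:shifts}
Let $3\le j\le J$, and let $\la\in F^\times$ satisfy $H(\la)\le nT_j^{-1/4}$. There are a nonzero $g\in\cO$, having $O(L)$ prime divisors, and a finite nonempty set $\cB\subset\cO$ with the following properties.

{\rm(a)} $g\cB\subset G$ and $\la g\cB\subset G$.

{\rm(b)} Put $\cP'=\{\p\in\cP ~:~ \N\p\le T_{j-1},\ \p\nmid g\}$. Fix $a\in P_3$ and choose $x\in\cB$ uniformly at random. Then the joint distribution of the events $\p\mid a+gx$, $\p\in\cP'$, is within $O(L^{-10})$ in total variation of that of independent events with probabilities $1/\N\p$.
\end{lemma}
{\bf Proof of the lemma.}
Put $h=T_j^{1/(20d^2)}$, and let $\cB=\cB(h)$ be defined as in (\ref{f:B}) from the basis $b_1,\dots,b_k$.
Write $\la=u/v$ with $u,v\in\cO(Z)$, where $Z^k=\sqrt D\,H(\la)$. Put $Y=X/(hZL^C)$ with a large constant $C$. Then
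$$|\cO(Y/2)|\gtrsim T_j^{1/4}h^{-k}\ge h^{4d^2}\,.$$
For $y\in\cO(Y/2)$, the $2k$ numbers $ub_iy$ and $vb_iy$ lie in $\cO(X)$. By Proposition \ref{p:critical} and Lemma \ref{l:lattice}(a), this box is covered by $\lesssim h^d$ translates of $P[1/(20d^2h)]$.
So the $2k$ numbers can be distributed among the translates in $\lesssim h^{2d^2}$ ways, and two different elements $y,y'$ give the same distribution.
Put $g=v(y-y')$. Then all $b_ig$ and $\la b_ig$ lie in $P[1/(10d^2h)]$. Hence $g\cB$ and $\la g\cB$ lie in $P[1/(10d)]$, and they lie in $\cO(X)$ by the choice of $Y$. This proves (a).
Also $g\in\cO(X)$, so $g$ has $O(L)$ prime divisors.

For $I\subset\cP'$ put $q_I=\prod_{\p\in I}\N\p$. This number is coprime to the index of $\sum_i\Z b_i$ in $\cO$. So the residue of $x$ modulo $q_I\cO$ is within $O(q_I/h)$ of uniform in total variation. Consequently
\begin{equation}\label{f:equid}
\Pr\{\p\mid a+gx\ \mbox{for all }\p\in I\}=1/q_I+O(q_I/h)\,.
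\end{equation}
Put $m=\lfloor\ell^{3/2}\rfloor$ and $s=\sum_{\p\in\cP'}1/\N\p\le2\ell$. For $|I|\le m$, consider the probability that $I$ is exactly the set of primes of $\cP'$ dividing $a+gx$.
By the Bonferroni inequalities, it lies between the inclusion--exclusion sums truncated after $m-1$ and after $m$ additional primes. The same is true in the independent model.

The errors from (\ref{f:equid}) in all these sums together are $O(T_{j-1}^{5m}/h)$. In the model the two truncations differ by at most $s^m/(m!\,q_I)$, and the sum of this over $I$ is at most $e^ss^m/m!$.
Finally, the model assigns probability at most $s^m/m!$ to the sets with $|I|>m$. All three quantities are $O(L^{-10})$, which proves (b).

\bigskip

This gives an upper bound sieve on each line.

\begin{lemma}\label{l:sieve}
Let $j$ and $\la$ be as in Lemma \ref{l:shifts}, and let $i\in\{1,2\}$. Let $w_\p\in[0,1]$, $\p\in\cP$, be weights with $w_\p=1$ for $\N\p>T_{j-1}$.
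For $\mu\in F^\times$, let $w(\mu)$ be the product of the $w_\p$ over those $\p\in\cP$ with $\mathrm{ord}_\p\,\mu\ne0$. Then
$$\sum_{\substack{a,c\ne0\\ a,\,c,\,\la a,\,\la c\in P_i}}w(c/a)\ll\exp\Big(-2\sum_{\p\in\cP}\frac{1-w_\p}{\N\p}\Big)\,r_{P_{i+1}}(\la)^2\,.$$
\end{lemma}
{\bf Proof of the lemma.}
Put $A_i=P_i\cap\la^{-1}P_i$. We may assume that the sum is nonempty, so that $|A_{i+1}|\le2r_{P_{i+1}}(\la)$.
Let $f(a,c)$ be the product of the $w_\p$ over those $\p\in\cP'$ which divide exactly one of $a$ and $c$. Then $w(c/a)\le f(a,c)$.
For $x,y\in\cB$ we have $A_i-gx\subset A_{i+1}$ and $A_i-gy\subset A_{i+1}$. So our sum is at most
$$\sum_{a,c\in A_{i+1}}f(a+gx,c+gy)\,.$$
Average over independent $x,y\in\cB$. By Lemma \ref{l:shifts}(b), each term has mean
$$\prod_{\p\in\cP'}\Big(1-\frac{2(1-w_\p)}{\N\p}\Big(1-\frac1{\N\p}\Big)\Big)+O(L^{-10})\,.$$
The primes of $\cP$ dividing $g$ contribute $O(L/T_1)$ to $\sum1/\N\p$. The exponential in the statement is at least $L^{-3}$ by (\ref{f:primes}). Hence the mean is bounded by a constant times this exponential, as required.

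\bigskip

For $1/\log4\le\a\le1$, let $P^{(\a)}$ be the set of nonzero $a\in P_1$ which are not divisible by $\p^2$ for any $\p\in\cP$ and have at most $(\a+\e)\e\ell$ prime divisors in each $\cP_j$. Put
$$Q(y)=y\log y-y+1\,.$$

\begin{lemma}\label{l:energy}
One has $\E(P^{(\a)})\le n^2L^{2\a\log2-1-2Q(\a)+O(\e)}$.
\end{lemma}
{\bf Proof of the lemma.}
We count quadruples $(a,\la a,\mu a,\la\mu a)$ of elements of $P^{(\a)}$. By symmetry we may assume that $H(\mu)\le H(\la)$.
By (\ref{f:quad}) and Lemma \ref{l:heights}(c), the quadruples with $H(\la)\in[h,2h)$ and $H(\mu)\in[h',2h')$ number $\lesssim nhh'$.
So for a suitable constant $C$, those with $H(\la)H(\mu)\le nL^{-C}$ number $O(n^2L^{-10})$ and can be ignored. By (\ref{f:quad}), the others satisfy
$$H(\la)H(\mu)\approx n\,,\qquad H(\la)\ge n^{1/3}\,,\qquad H(\mu)<n\,.$$
Divide them into $J$ classes. Class $0$ is given by $H(\mu)<T_1$, and class $j$, for $1\le j<J$, by $T_j\le H(\mu)<T_{j+1}$.

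Fix a class $j$ and put $\beta=\e\max(j-2,0)$. Call a prime of $\cP$ \textit{small} if it lies in $\cP_1\cup\dots\cup\cP_{j-2}$, and \textit{large} otherwise.
Define two functions $w_1,w_2$ as in Lemma \ref{l:sieve}. Both have weight $\a/2$ at the small primes. At the large primes, $w_1$ has weight $1$ and $w_2$ has weight $\a$.

At each $\p\in\cP$, all four entries of a quadruple have valuation $0$ or $1$. So at most one of $\mathrm{ord}_\p\,\la$ and $\mathrm{ord}_\p\,\mu$ is nonzero, and if one is, then $\p$ divides exactly two entries.
Thus at most $2(\a+\e)\e\ell$ primes of each $\cP_i$ occur in $\la$ or $\mu$, and none occurs in both. It follows that
\begin{equation}\label{f:weight}
w_1(\mu)w_2(\la)\ge L^{2\a\beta\log(\a/2)+2\a(1-\beta)\log\a-O(\e)}\,.
\end{equation}

Let $\Sigma$ be the sum of $w_1(\mu)w_2(\la)$ over the class, and let $S$ be the set of $\la$ which occur in it. We first fix $\la$ and sum over the pairs $(a,\mu a)$. This gives
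\begin{equation}\label{f:first}
\Sigma\ll L^{-(2-\a)\beta+o(1)}\sum_{\la\in S}w_2(\la)\,r_{P_2}(\la)^2\,.
\end{equation}
For $j\ge3$, this follows from Lemma \ref{l:sieve} and (\ref{f:primes}), because $H(\la)\lesssim n/T_j$. For $j\le2$ it is trivial, because $\beta=0$.

The sum in (\ref{f:first}) counts quadruples $(a,\la a,\mu a,\la\mu a)$ of nonzero elements of $P_2$, with $\la\in S$ and weight $w_2(\la)$.
Every $\la\in S$ has $H(\la)\gtrsim\max(n/T_{j+1},n^{1/3})$. So by (\ref{f:quad}) all these quadruples satisfy
$$H(\mu)\le T:=L^{O(1)}\min(T_{j+1},n^{2/3})\le n^{3/4}\,.$$
Now fix $\mu$, drop the condition $\la\in S$, and sum over the pairs $(a,\la a)$. Apply Lemma \ref{l:sieve} with $\mu$ in place of $\la$ and $J$ in place of $j$, and then use (\ref{f:lowheight}). Since $\log T\ll L^{\beta+3\e}$, we obtain
$$\sum_{\la\in S}w_2(\la)\,r_{P_2}(\la)^2\le n^2L^{\beta-(2-\a)\beta-2(1-\a)(1-\beta)+O(\e)}\,.$$
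Combine this with (\ref{f:weight}) and (\ref{f:first}). The class contains at most $n^2L^{\gamma+O(\e)}$ quadruples, where
$$\gamma=\beta\big(1-4Q(\a/2)\big)-2(1-\beta)Q(\a)=\beta(2\a\log2-1)-2Q(\a)\,.$$
As $\beta\le1$ and $2\a\log2\ge1$, the lemma follows.

\bigskip

To count the elements of $P^{(\a)}$, take $g$, $\cB$ and $\cP'$ from Lemma \ref{l:shifts} with $\la=1$ and $j=J$.
Call $a\in P_1$ \textit{exceptional} if it is zero, or divisible by $\p^2$ for some $\p\in\cP$, or divisible by a prime of $\cP\setminus\cP'$. By (\ref{f:div}), there are $O(nL^{-10})$ exceptional elements.

Let $\nu_j(a)$ be the number of primes of $\cP_j\cap\cP'$ which divide $a$. Le Cam's inequality says that a sum of independent indicators with means $p_i$ is within $\sum p_i^2$ in total variation of a Poisson variable with the same mean. Together with Lemma \ref{l:shifts}(b) and (\ref{f:primes}), it gives the following.

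\medskip
$(*)$ \textit{For every $a\in P_1$ and uniformly random $x\in\cB$, the vector $(\nu_j(a+gx))_{j=1}^{J-2}$ is within $O(L^{-10})$ in total variation of a vector of independent Poisson variables with means $\e\ell+o(\ell)$.}

\bigskip
\noindent{\bf Proof of Theorem \ref{t:main}.}
By Freiman's theorem, $A$ lies in a convex progression $P$ of rank $O_K(1)$ and volume $n$, where $|A|\le n\ll_K|A|$. If $P$ is not critical, take $A'=A\setminus\{0\}$ and apply Lemma \ref{l:outside}.

Let $P$ be critical, and normalize $A$ together with $P$. For each $x\in\cB$ we have $P_0-gx\subset P_1$. Hence the number of nonexceptional elements of $P_0$ outside $P^{(1)}$ is at most
$$\sum_{a\in P_1}\Pr\{\nu_j(a+gx)>(1+\e)\e\ell\ \mbox{for some }j\}\,.$$
By $(*)$ and Chebyshev's inequality, this is $o(n)$. So the set
$$A'=(A\setminus\cN)\cup(A\cap P^{(1)})$$
has $(1-o(1))|A|$ elements. Since $Q(1)=0$, Lemmas \ref{l:outside} and \ref{l:energy} together with (\ref{f:energy}) give
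$$\E(A')\le n^2L^{2\log2-1+O(\e)}\,.$$
The number $\e=1/J$ can be taken arbitrarily small, so the first assertion follows. The bound for $|AA|$ follows from it by (\ref{f:energy}).

\bigskip
\noindent{\bf Proof of Theorem \ref{t:GAP}.}
Let $P$ be the progression (\ref{f:hull}). It has rank $d=s+1$ and volume $n$, with $|A|\le n\ll|A|$.
If $|A\setminus\cN|\ge|A|/2$, then $|AA|\gg n^2/\ell$ by Lemma \ref{l:outside} and (\ref{f:energy}). So we may assume that $P$ is critical and normalized, and that $|A\cap\cN|\ge|A|/2$.

The elements of $P[1/(10d)]$ have coordinates $x_0=0$ and $|x_i|\le N_i/(10d)$. Therefore at least $4|A|/5$ elements $a\in A$ satisfy $a+G\subset A$. Let $A_0$ be the set of those which lie in $\cN$.
Then $|A_0|\ge3|A|/10$, and $A_0+gx\subset A\cap P_1$ for every $x\in\cB$.

Take $\a=1/\log4$, so that $2\a\log2=1$ and $2Q(\a)=\delta$. By Stirling's formula, a Poisson variable with mean $\e\ell+o(\ell)$ takes the value $\lfloor\a\e\ell\rfloor$ with probability $L^{-\e Q(\a)+o(1)}$. Thus $(*)$ gives
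\begin{align*}
|A\cap P^{(\a)}|&\ge\sum_{a\in A_0}\Pr\{\nu_j(a+gx)\le(\a+\e)\e\ell\ \mbox{for all }j\}-O(nL^{-10})\\
&\ge nL^{-Q(\a)-o(1)}\,.
\end{align*}
By Lemma \ref{l:energy} and (\ref{f:energy}),
$$|AA|\ge\frac{n^4L^{-4Q(\a)-o(1)}}{n^2L^{-2Q(\a)+O(\e)}}\ge n^2L^{-\delta-O(\e)}\,.$$
Since $\e$ is arbitrarily small, the theorem is proved.

\begin{note}
As in \cite{XZ}, the energy bound of Theorem \ref{t:main} and the Cauchy--Schwarz inequality give an asymmetric version. If $A,B\subset\R$ both have doubling at most $K$ and $\min(|A|,|B|)\to\infty$, then
$$|AB|\ge|A||B|(\log|A|\log|B|)^{1/2-\log2-o(1)}\,.$$
The terms $o(1)$ in our results are ineffective, because Lemma \ref{l:mertens} rests on the Brauer--Siegel theorem.
\end{note}

\end{document}
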